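\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{prior}{Theorem}
\renewcommand{\theprior}{\Alph{prior}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\VC}{VC}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sn}{\mathbb S^{n-1}}

\title[Margins and VC Dimension]{Margins, Dithered Hemispheres, and VC Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the VC dimension needed to extend halfspaces with a margin to total functions. Fix $0<\gamma<1$, and let $F$ be any $\pm1$ valued function on $\Sn\times\Sn$ such that
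\[
F(x,y)=\sgn\langle x,y\rangle \qquad\text{whenever } |\langle x,y\rangle|\ge\gamma .
\]
We show that the functions $F(x,\cdot)$ form a class of VC dimension at least $c_\gamma\, n/\log n$. This gives a negative answer to a question of Alon, Hanneke, Holzman and Moran, who asked if a bound independent of $n$ is possible. The order $n/\log n$ is attained, so hemispheres are not the best extension. More precisely, the least VC dimension is $n\log(1/\gamma)/\log(n/\gamma)$, up to absolute constants, for all $\gamma\le 1-n^{-1/2}$. There are similar bounds for total extensions of the Gap Hamming problem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

This paper concerns one bit measurements whose value is prescribed only away from the separating hyperplane. Let $\Sn$ be the unit sphere of $\mathbb R^n$, with $n\ge2$. The measurement of $x\in\Sn$ in the direction $y\in\Sn$ is $\sgn\langle x,y\rangle$, and the directions with a positive answer form a hemisphere. Hemispheres have VC dimension $n$. If only the pairs with $|\langle x,y\rangle|\ge\gamma$ are counted, then at most $\gamma^{-2}$ directions can be shattered, in any dimension. This is the classical reason that classifiers with a large margin generalize.

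For a $\pm1$ valued function $F$ of two variables, put $H_x:=\{y: F(x,y)=1\}$, and let $\VC(F)$ be the VC dimension of the family $\{H_x\}$. Logarithms are to base $2$, and the constants implied by $\lesssim$ and $\simeq$ are absolute.

\begin{definition}\label{d:completion}
Let $0<\gamma<1$. A function $F:\Sn\times\Sn\to\{-1,1\}$ is a \emph{$\gamma$-completion} if $F(x,y)=\sgn\langle x,y\rangle$ whenever $|\langle x,y\rangle|\ge\gamma$. We write $V(n,\gamma)$ for the least value of $\VC(F)$ over all $\gamma$-completions.
\end{definition}

No regularity of $F$ is assumed. In the theory of partial concept classes of Alon, Hanneke, Holzman and Moran \cite{AHHM}, the family $\{H_x\}$ is called a \emph{disambiguation} of the halfspaces with margin $\gamma$. Using lower bounds from communication complexity, those authors built a partial class of VC dimension one, all of whose disambiguations have infinite VC dimension. They left open the case of their main example: \emph{do halfspaces with margin $\gamma$ have a disambiguation whose VC dimension is bounded in terms of $\gamma$ alone?} A positive answer would make learning with a margin a special case of classical VC theory.

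Two relatives of this question have been answered by topological methods. Hatami, Hosseini and Meng \cite{HHM} showed that a completion of the form $\sgn\langle\Phi(x),\Psi(y)\rangle$ requires $\Phi$ and $\Psi$ to take values in dimension at least $n$. Blondal, Hatami, Hatami, Lalov and Tretiak \cite{BHHLT} settled the online version, raised in \cite{CHHH}.

\begin{prior}\label{t:prior}
\textup{[Littlestone Dimension]} For fixed $0<\gamma<1$, the least Littlestone dimension of a $\gamma$-completion tends to infinity with $n$.
\end{prior}

This does not bound $V(n,\gamma)$, since a class of VC dimension one can have infinite Littlestone dimension. The VC question is studied further by Chornomaz, Moran and Waknine \cite{CMW}. To our knowledge, for fixed $\gamma$ no lower bound on $V(n,\gamma)$ that grows with $n$ was available, nor any upper bound that is $o(n)$. We find its order in both parameters.

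\begin{theorem}\label{t:main}
\textup{[VC Dimension of Completions]} For all $n\ge2$ and $0<\gamma\le1-n^{-1/2}$,
\begin{equation}\label{e:main}
V(n,\gamma)\simeq \frac{n\log(1/\gamma)}{\log(n/\gamma)} .
\end{equation}
The lower bound holds for all $0<\gamma<1$.
\end{theorem}

So the answer to the question is no. Moreover, the logarithm in the denominator is necessary.
\begin{quote}
\emph{A fixed margin lowers the VC dimension from $n$ to the order $n/\log n$, and no further.}
\end{quote}

The proof of the lower bound uses only finitely many $x$ and $y$. It therefore applies as well to the weaker notion of disambiguation in \cite{AHHM}, which asks for agreement only on finite samples. Restricting to subspaces of growing dimension gives the next statement.

\begin{corollary}\label{c:hilbert}
For every $0<\gamma<1$, every disambiguation of the halfspaces with margin $\gamma$ on the unit sphere of $\ell^2$ has infinite VC dimension.
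\end{corollary}

For $\gamma>1/\sqrt2$ this partial class has VC dimension one. Indeed, two directions can receive equal prescribed signs only if their angle is acute, and opposite signs only if it is obtuse. Thus the phenomenon found in \cite{AHHM} has a geometric example with an elementary proof.

There is also a version on the Hamming cube, in which only one side of the margin needs to be prescribed.

\begin{theorem}\label{t:cube}
\textup{[Hamming Cube]} Let $F:\{-1,1\}^n\times\{-1,1\}^n\to\{-1,1\}$ equal $1$ whenever $x$ and $y$ differ in at most $k$ coordinates. Suppose either that $F=-1$ on at least half of all pairs, or that $F=-1$ whenever $x$ and $y$ agree in at most $k$ coordinates. Then
\[
\VC(F)\ge\frac{k^2}{3n\log(16n^2+1)} .
\]
\end{theorem}

With $k=\epsilon n$, for fixed $0<\epsilon<\frac12$, the second alternative says that $F$ is a total extension of the \emph{Gap Hamming} problem. In this case the order $n/\log n$ is sharp, by Theorem~\ref{t:main} with $\gamma=1-2\epsilon$. The partial problem is solved with public coins and $O_\epsilon(1)$ bits of one-way communication, by sampling coordinates.

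\begin{corollary}\label{c:comm}
For fixed $0<\epsilon<\frac12$, every total extension of Gap Hamming has Littlestone dimension $\Omega(n/\log n)$. Its public coin communication complexity is $\Omega(n/\log n)$ for one-way protocols, and $\Omega(\log n)$ for two-way protocols.
\end{corollary}

Indeed, let $v=\VC(F)$. The Littlestone dimension is at least $v$, and the one-way complexity is $\Omega(v)$ by \cite{KNR}. Also, $F$ contains the inner product matrix on $\lfloor\log v\rfloor$ bits, whose two-way complexity is $\Omega(\log v)$ by \cite{CG}. For comparison, the lower bound on Littlestone dimension in \cite{BHHLT} grows at most logarithmically, and the communication bound there is $\Omega(\log\log n)$.

\medskip

We turn to the method. Bilyk and Lacey \cite{BL} analyze one bit sensing through the \emph{wedges} $W_{x,x'}:=H_x\triangle H_{x'}$. Random measurements cut the set of signals into cells. The size of a cell is measured by the probability of its wedges, and VC dimension controls the wedges for every sampling distribution at once. None of this requires the $H_x$ to be hemispheres. We apply it to an unknown completion, with a sampling distribution that shrinks to a random point $Y$, one coordinate at a time. Because the cells are small, fixing a coordinate barely changes the average of $F$. Because there are few cells, a signal $X$ retains enough freedom inside its cell to follow $Y$.

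To state the outcome, let $q\ge2$ be even, and let
\[
Q:=\bigl\{\pm\tfrac1q,\pm\tfrac3q,\dotsc,\pm\tfrac{q-1}q\bigr\}
\]
be the midpoints of the $q$ equal subintervals of $[-1,1]$. For a probability measure $p$ on $Q$, with Shannon entropy $\Ent(p)$, set $\Delta(p):=\log q-\Ent(p)\ge0$. Let $\pi_p$ be the \emph{monotone coupling} of $p$ with the uniform measure on $Q$. This is the joint law of the two quantile functions, evaluated at one uniform point of $(0,1)$.

\begin{theorem}\label{t:coupling}
\textup{[Coupling]} Let $F:Q^n\times Q^n\to\{-1,1\}$ have $\VC(F)\le v$. Let $\rho$ be the proportion of pairs at which $F=-1$, and put $s:=\lceil 8qn\log q\rceil$. There are random vectors $X,Y\in Q^n$, $\sigma$-fields $\mathcal F_1\subset\dots\subset\mathcal F_n$, and random probability measures $p_1,\dotsc,p_n$ on $Q$ with these properties.
\begin{enumerate}
\item The measure $p_t$ and the pairs $(X_i,Y_i)$, $i<t$, are $\mathcal F_t$-measurable. Given $\mathcal F_t$, the pair $(X_t,Y_t)$ has law $\pi_{p_t}$. In particular, $Y$ is uniform on $Q^n$.
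\item $\E\sum_{t=1}^n\Delta(p_t)\le v\log(ns+1)$.
\item $\bigl|\PP(F(X,Y)=-1)-\rho\bigr|\le\frac1{16}$.
\end{enumerate}
\end{theorem}

When $v$ is small, the first two conclusions make $X$ and $Y$ strongly correlated. The third says that $F(X,Y)$ is nevertheless distributed almost as if they were independent.

Several ingredients come from elsewhere. Coupling coordinate by coordinate, at a cost measured by entropy, is Marton's method \cite{Marton}; see also \cite{Talagrand}. Bounding the uncertainty of a posterior by the information in the labels, and the latter by Sauer's Lemma, goes back to Haussler, Kearns and Schapire \cite{HKS}. The shrinking measures are a discrete relative of Eldan's stochastic localization \cite{Eldan}. Gavinsky \cite{Gavinsky} and G\"o\"os et al.\ \cite{GHRSSY} also cross a promise gap in small steps, to prove query and communication lower bounds for total extensions of other partial functions. Our upper bound uses random thresholds, or \emph{dithers}, which are familiar in one bit sensing \cite{DM}. Here successive binary digits of the dither depend on more and more of the signal.

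\medskip

Theorem~\ref{t:coupling} is proved in \S\ref{s:coupling}. The lower bounds in Theorems~\ref{t:main} and~\ref{t:cube} follow in \S\ref{s:lower}, from three choices of $q$. The optimal completions are constructed in \S\ref{s:upper}. The standard facts that we use, and two elementary lemmas, are in \S\ref{s:background}.

\section{Small Cells and Couplings: Proof of Theorem~\ref{t:coupling}}\label{s:coupling}

For nonempty $A,B\subset Q^n$, let $f_A(z)$ be the proportion of $x\in A$ with $F(x,z)=-1$. Define
\[
\rho(A,B):=\avg_{z\in B}f_A(z),
\qquad
w(A,B):=\avg_{x,x'\in A}\frac{|W_{x,x'}\cap B|}{|B|}=\avg_{z\in B}\,2f_A(z)\bigl(1-f_A(z)\bigr).
\]
Thus $w(A,B)$ is the mean wedge distance within the cell $A$, for directions drawn from $B$.

\subsection{The Construction}
Start with $A=Q^n$, and run rounds $t=1,\dotsc,n$. In round $t$, put
\[
B_t:=\{z\in Q^n : z_i=Y_i \text{ for all } i<t\},
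\]
and let $A_{t,0}$ be the current cell. Each random choice below has the stated law conditionally on all earlier choices.

\smallskip
\emph{Measurement steps.} For $j=1,\dotsc,s$, draw $Z_{t,j}$ uniformly from $B_t$. Then draw a label $L_{t,j}\in\{-1,1\}$, equal to $-1$ with probability $f_{A_{t,j-1}}(Z_{t,j})$. Put
\[
A_{t,j}:=\{x\in A_{t,j-1} : F(x,Z_{t,j})=L_{t,j}\}.
\]

\emph{Coordinate step.} Let $\mathcal F_t$ be generated by all choices so far, and let $p_t$ be the law of the $t$th coordinate of a uniform element of $A_{t,s}$. Draw $(X_t,Y_t)$ from $\pi_{p_t}$, and put
\[
A_{t+1,0}:=\{x\in A_{t,s} : x_t=X_t\}.
\]

Each step partitions the current cell, and selects a part with probability proportional to its size. So the cell is never empty, and at the end $A_{n+1,0}=\{X\}$ and $B_{n+1}=\{Y\}$. The first conclusion of the Theorem holds by construction. Since the cells are nested,
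\begin{equation}\label{e:consistent}
L_{t,j}=F(X,Z_{t,j})\qquad\text{for all } t,j .
\end{equation}

\subsection{The Information in the Labels}
Let $h$ be the binary entropy function, and set
\[
I:=\sum_{t=1}^n\sum_{j=1}^s\E\, h\bigl(f_{A_{t,j-1}}(Z_{t,j})\bigr).
\]
The expected decrease of $\log|A|$ in a measurement step is the corresponding term of $I$. In a coordinate step it is $\E\Ent(p_t)$. The total decrease is $n\log q$, so that
\begin{equation}\label{e:I}
\E\sum_{t=1}^n\Delta(p_t)=I\le n\log q .
\end{equation}

To bound $I$ in terms of $v$, list the directions, the labels and the coordinates of $Y$ in the order in which they were drawn, leaving out the $X_t$:
\[
Z_{1,1},L_{1,1},\dotsc,Z_{1,s},L_{1,s},Y_1,Z_{2,1},L_{2,1},\dotsc,Y_n .
\]
Let $\mathbf L$ be the sequence of labels, and let $\mathbf Z$ be the sequence of all other entries. Expand $\Ent(\mathbf Z,\mathbf L)$ by the chain rule along this list.

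Given the whole past, $Y_t$ is uniform on $Q$, and $Z_{t,j}$ is uniform on $B_t$, a set determined by $Y_1,\dotsc,Y_{t-1}$. Hence the terms for these entries are unchanged if the labels are dropped from the conditioning, and they sum to $\Ent(\mathbf Z)$. The term for $L_{t,j}$ can only decrease if we also condition on $X_1,\dotsc,X_{t-1}$, and it then becomes the corresponding term of $I$. Therefore
\[
I\le\Ent(\mathbf Z,\mathbf L)-\Ent(\mathbf Z)=\Ent(\mathbf L\mid\mathbf Z).
\]
By \eqref{e:consistent}, $\mathbf L$ is the sign pattern of one of the sets $H_x$ on $ns$ directions, which are determined by $\mathbf Z$. By Sauer's Lemma \eqref{e:sauer}, there are at most $(ns+1)^v$ such patterns. So $I\le v\log(ns+1)$, and with \eqref{e:I} this is the second conclusion.

\subsection{The Value of $F$}
The quantity $\rho(A,B)$ starts at $\rho$, and ends at the indicator of $F(X,Y)=-1$. We follow its expectation through the two kinds of steps.

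In a measurement step $B$ is fixed, and for every $z$ the conditional mean of $f_{A_{t,j}}(z)$, given the earlier steps, is $f_{A_{t,j-1}}(z)$. So $\E\rho(A,B)$ does not change. By concavity of $f(1-f)$, the quantity $\E w(A,B)$ does not increase. Since $h(f)\ge4f(1-f)$, and $Z_{t,j}$ is uniform on $B_t$, for each $j$ we have
\[
\E\, w(A_{t,s},B_t)\le\E\, w(A_{t,j-1},B_t)\le\tfrac12\,\E\, h\bigl(f_{A_{t,j-1}}(Z_{t,j})\bigr).
\]
Averaging in $j$ and summing in $t$ shows that the cells are small:
\begin{equation}\label{e:small}
\sum_{t=1}^n\E\, w(A_{t,s},B_t)\le\frac I{2s}\le\frac1{16q}.
\end{equation}
The last inequality uses \eqref{e:I} and the choice of $s$.

For a coordinate step, condition on $\mathcal F_t$, and write $A=A_{t,s}$, $B=B_t$ and $p=p_t$. For $x\in A$ and $z\in B$, let
\[
D(x,z):=\frac{q\,\pi_p(x_t,z_t)}{p(x_t)} .
\]
The marginals of $\pi_p$ are $p$ and the uniform measure. Hence $0\le D\le q$, and $\avg_{x\in A}D(x,z)=1$ for every $z\in B$. The pairs with $(x_t,z_t)=(a,a')$ make up the proportion $p(a)/q$ of $A\times B$, and they are selected with probability $\pi_p(a,a')$. It follows that
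\begin{align*}
\E\bigl[\rho(A_{t+1,0},B_{t+1})\mid\mathcal F_t\bigr]-\rho(A,B)
&=\avg_{A\times B}\,(D(x,z)-1)\,\mathbf 1_{F(x,z)=-1}\\
&=\avg_{A\times B}\,(D(x,z)-1)\bigl(\mathbf 1_{F(x,z)=-1}-f_A(z)\bigr).
\end{align*}
In absolute value, this is at most
\[
q\avg_{A\times B}\bigl|\mathbf 1_{F(x,z)=-1}-f_A(z)\bigr|=q\,w(A,B).
\]
By \eqref{e:small}, the total change in $\E\rho(A,B)$ is at most $\frac1{16}$. This proves the third conclusion. \qed

\section{Lower Bounds: Proof of Theorem~\ref{t:cube} and Half of Theorem~\ref{t:main}}\label{s:lower}

We use one symmetry throughout. Replacing $F(x,y)$ by $-F(-x,y)$ replaces the sets $H_x$ by their complements, so it preserves $\VC(F)$. It preserves the property of being a $\gamma$-completion, as well as the Gap Hamming conditions. Since $Q=-Q$, it changes the proportion $\rho$ into $1-\rho$. We may therefore assume that $\rho\ge\frac12$, and then the vectors of Theorem~\ref{t:coupling} satisfy
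\begin{equation}\label{e:716}
\PP(F(X,Y)=-1)\ge\tfrac7{16}.
\end{equation}

\subsection{The Case of the Hamming Cube}
Take $q=2$, so that $s=16n$, and identify $Q^n$ with $\{-1,1\}^n$. Let $v=\VC(F)$. If $F(X,Y)=-1$, then $X$ and $Y$ differ in more than $k$ coordinates. By \eqref{e:716}, Lemma~\ref{l:scalar}(1) and the Cauchy--Schwarz inequality,
\[
\frac{7k}{16}\le\E\sum_{t=1}^n\mathbf 1_{X_t\ne Y_t}\le\E\sum_{t=1}^n\sqrt{\Delta(p_t)/2}\le\sqrt{\tfrac12\, nv\log(16n^2+1)} .
\]
As $2(7/16)^2>\frac13$, Theorem~\ref{t:cube} follows. \qed

\subsection{The Case of $\gamma\ge2^{-9}$}
Here and in the next case, $F$ is a $\gamma$-completion and $v=\VC(F)$. We have $v\ge1$, because $F(y,y)=1$ and $F(-y,y)=-1$. The right side of \eqref{e:main} is at most $n$, so we may assume that $n\ge1600^2$. Write $\hat x=x/|x|$, and regard $F$ as the function $(x,y)\mapsto F(\hat x,\hat y)$ on $Q^n\times Q^n$. We will always take $q\le2n$, so that $\log(ns+1)\lesssim\log n$.

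Let $q=2n$. By Lemma~\ref{l:scalar}(2) and Theorem~\ref{t:coupling},
\[
\E|X-Y|^2\le4v\log(ns+1)+\frac{8n}{q^2}\lesssim v\log n .
\]
By Markov's inequality, $|X-Y|^2\lesssim v\log n$ with probability at least $\frac78$. The variables $Y_t^2$ are independent, lie in $[0,1]$, and have mean at least $\frac14$. By Chebyshev's inequality, $|Y|^2\ge n/8$ with probability at least $\frac78$.

By \eqref{e:716}, there is an outcome for which both bounds hold and $F(\hat X,\hat Y)=-1$. The last condition forces $\langle\hat X,\hat Y\rangle<\gamma$, whence
\[
2(1-\gamma)<|\hat X-\hat Y|^2\le\frac{4|X-Y|^2}{|Y|^2}\lesssim\frac{v\log n}n .
\]
In this range $\log(1/\gamma)\lesssim1-\gamma$, and so the lower bound in \eqref{e:main} holds.

\subsection{The Case of $\gamma<2^{-9}$}
Let $q$ be the largest even integer not exceeding $\min\{1/(32\gamma),\sqrt n/100\}$. Then $q\ge16$, and $\log q\gtrsim\min\{\log(1/\gamma),\log n\}$. We claim that
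\begin{equation}\label{e:claim}
v\log(ns+1)>\tfrac1{64}\,n\log q .
\end{equation}
This suffices, since it gives
\[
v\gtrsim\frac{n\min\{\log(1/\gamma),\log n\}}{\log n}\ge\frac{n\log(1/\gamma)}{\log(n/\gamma)} .
\]

Suppose that \eqref{e:claim} fails. By Markov's inequality, $\sum_t\Delta(p_t)\le\frac18n\log q$ with probability at least $\frac78$. On this event, at least $n/2$ indices have $\Delta(p_t)\le\frac14\log q$. Put $a_t:=\E[X_tY_t\mid\mathcal F_t]$. By Lemma~\ref{l:scalar}(3), on the same event $\sum_ta_t\ge n/(16q)$.

The variables $X_tY_t-a_t$ are martingale differences, each of variance at most one. Therefore
\[
\PP\Bigl(\Bigl|\langle X,Y\rangle-\sum_ta_t\Bigr|\ge\frac n{32q}\Bigr)\le\frac{1024q^2}n\le\frac18 .
\]
Since $|X|,|Y|\le\sqrt n$, with probability at least $\frac34$ we have $\langle\hat X,\hat Y\rangle\ge1/(32q)\ge\gamma$, and hence $F(\hat X,\hat Y)=1$. This contradicts \eqref{e:716}. The lower bound in Theorem~\ref{t:main} is proved. \qed

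\section{Dithered Hemispheres: The Upper Bound in Theorem~\ref{t:main}}\label{s:upper}

\subsection{The Case of $\gamma\le\frac12$}
Hemispheres give $V(n,\gamma)\le n$. This is the required bound if $n$ is bounded, or if $\gamma<n^{-1/10}$. So assume that $n$ is large and $n^{-1/10}\le\gamma\le\frac12$.

Let $K\subset\Sn$ be a $\gamma/4$-net for the Euclidean metric, with $|K|\le(9/\gamma)^n$, and let $\bar x$ be a point of $K$ nearest to $x$. Then $|\langle x,y\rangle-\langle\bar x,\bar y\rangle|\le\gamma/2$. We will construct $F$ on $K\times K$, equal to $\sgn\langle x,y\rangle$ when $|\langle x,y\rangle|\ge\gamma/2$. Then $F(\bar x,\bar y)$ is a $\gamma$-completion with the same VC dimension. Set
\[
\ell:=\lceil n\log(9/\gamma)\rceil,\qquad J:=\lfloor\tfrac1{10}\log n\rfloor,\qquad b:=\lceil\ell/J\rceil .
\]
Thus $|K|\le2^\ell$, and $b$ is comparable to the right side of \eqref{e:main}. We show that $\VC(F)<32b$ can be achieved.

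Consider the rooted tree of depth $J$ in which each internal node has $2^b$ children. Since $bJ\ge\ell$, we can identify the points $x\in K$ with distinct leaves. For a node $u$, let $u|_j$ be the node at depth $j$ on the path from the root to $u$. The construction uses one bit for each node and each direction.

\begin{lemma}\label{l:bits}
There are bits $\xi(u,y)\in\{0,1\}$, indexed by the non-root nodes $u$ and the points $y\in K$, with the following property. Let $u$ be an internal node, let $R\subset K$ have $|R|\ge16b$, and let $\tau\in\{0,1\}^R$. Then fewer than $M:=96\ell$ children $u'$ of $u$ satisfy
\begin{equation}\label{e:heavy}
\bigl|\{y\in R:\xi(u',y)=\tau_y\}\bigr|>\tfrac34|R| .
\end{equation}
\end{lemma}

\begin{proof}
Choose the bits independently and uniformly. Fix $u$, $R$ and $\tau$, and let $r=|R|$. By Hoeffding's inequality, a given child satisfies \eqref{e:heavy} with probability at most $e^{-r/8}\le2^{-r/8}$, and different children are independent. So the probability that some $M$ children all do so is at most
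\[
2^{bM}2^{-rM/8}\le2^{-rM/16}=2^{-6\ell r}.
\]
There are at most $2^{bJ}\le2^{2\ell}$ internal nodes, and at most $2^{(\ell+1)r}\le2^{2\ell r}$ pairs $(R,\tau)$ with $|R|=r$. The total probability of failure is at most $\sum_{r\ge1}2^{-2\ell r}<1$.
\end{proof}

Fix such bits, and define the dither by its binary digits,
\[
T(x,y):=\sum_{j=1}^J2^{J-j}\,\xi(x|_j,y)\in\{0,1,\dotsc,2^J-1\}.
\]
Let $\varphi:\mathbb R\to\mathbb R$ be the continuous function that equals $-\frac12$ on $(-\infty,-\gamma/2]$, equals $2^J-\frac12$ on $[\gamma/2,\infty)$, and is affine in between. Put
\begin{equation}\label{e:F}
F(x,y):=\begin{cases}
\phantom{-}1&\text{if }\varphi(\langle x,y\rangle)>T(x,y),\\
-1&\text{otherwise.}
\end{cases}
\end{equation}
This equals $\sgn\langle x,y\rangle$ when $|\langle x,y\rangle|\ge\gamma/2$.

Fix $S\subset K$ with $|S|=32b$. We count the patterns $(F(x,y))_{y\in S}$, for $x\in K$, in two stages. First, the values $\varphi(\langle x,y\rangle)$ are fixed to within one unit, at a negligible cost. Second, they are compared with the dither, one digit at a time.

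\smallskip
For the first stage, apply Lemma~\ref{l:perceptron} with $\kappa=\gamma2^{-J-2}$, and note that $\kappa^{-2}\le16n^{2/5}$. For each vector $x'$ that the Lemma provides, and each $y\in S$, let $\sigma_y$ be an element of $\{0,\dotsc,2^J-1\}$ nearest to $\varphi(\langle x',y\rangle)$. This gives a family $\Sigma$ of vectors $\sigma=(\sigma_y)_{y\in S}$, with
\begin{equation}\label{e:Sigma}
\log|\Sigma|\le16n^{2/5}\log(64b+1).
\end{equation}
The function $\varphi$ has Lipschitz constant $2^J/\gamma$. So for every $x\in K$ there is a $\sigma\in\Sigma$ such that
\begin{equation}\label{e:compatible}
|\varphi(\langle x,y\rangle)-\sigma_y|\le\tfrac14+\tfrac12<1,\qquad y\in S .
\end{equation}

\smallskip
For the second stage, fix $\sigma\in\Sigma$, and consider only those $x$ that satisfy \eqref{e:compatible}. Both $T(x,y)$ and $\sigma_y$ are integers. If they are different, then $F(x,y)=\sgn(\sigma_y-T(x,y))$, and this sign is decided by the first binary digit in which they differ.

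For a node $u$ of depth $j$, define the set of \emph{undecided} directions
\[
R(u):=\{y\in S:\ \xi(u|_i,y)\text{ is the $i$th binary digit of $\sigma_y$ for all } 1\le i\le j\}.
\]
Here $\sigma_y$ is written with $J$ digits, the most significant first. For $x$ below $u$, the values $F(x,y)$ with $y\in S\setminus R(u)$ are determined by $u$ and $\sigma$.

Follow the path from the root to $x$, and stop at the first node $u$ that is a leaf or has $|R(u)|<16b$. Each stopping node accounts for at most $2^{16b}$ patterns. Indeed, a leaf determines $x$, and at any other stopping node only the values on $R(u)$ can vary.

It remains to count the stopping nodes. Call a step from $u$ to a child $u'$ \emph{heavy} if $|R(u')|>\frac34|R(u)|$, and \emph{light} otherwise. Before the path stops, Lemma~\ref{l:bits} applies with $R=R(u)$, and with $\tau_y$ the next digit of $\sigma_y$. So there are fewer than $M$ choices for a heavy step. There are at most $2^b$ choices for a light step. Since $(\frac34)^3\cdot32b<16b$, a path takes at most three light steps before it stops. There are fewer than $2^{J+1}$ words of length at most $J$ in the two kinds of steps. Hence there are at most $2^{J+1}M^J2^{3b}$ stopping nodes.

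\smallskip
Combining the two stages, the logarithm of the number of patterns on $S$ is at most
\[
\log|\Sigma|+(J+1)+J\log M+19b\le19b+O(n^{2/5}\log n),
\]
by \eqref{e:Sigma}. As $b\gtrsim n/\log n$, this is less than $32b=|S|$ for large $n$. So $S$ is not shattered, and $\VC(F)<32b$.

\subsection{The Case of $\frac12<\gamma\le1-n^{-1/2}$}
We must show that $V(n,\gamma)\lesssim(1-\gamma)n/\log n$. For $\gamma\le\frac78$, this follows from $V(n,\gamma)\le V(n,\frac12)$. For $\gamma>\frac78$, put
\[
\epsilon:=\sqrt{2(1-\gamma)},\qquad m:=\lfloor1/(4\epsilon^2)\rfloor,\qquad n':=\lceil n/m\rceil .
\]
Then $1\le m\le\sqrt n$ and $\sqrt n\le n'\lesssim(1-\gamma)n$.

Split the coordinates into $m$ blocks of size at most $n'$. Let $P_1,\dotsc,P_m:\mathbb R^n\to\mathbb R^{n'}$ be the restrictions to these blocks, padded with zeros. For each $x\in\Sn$, choose $i=i(x)$ with $|P_ix|\ge m^{-1/2}\ge2\epsilon$. By the previous case, there is a $\frac12$-completion $F'$ in dimension $n'$ with $\VC(F')\lesssim n'/\log n'$. Define
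\[
F(x,y):=F'\Bigl(\frac{P_ix}{|P_ix|},\frac{P_iy}{|P_iy|}\Bigr),\qquad i=i(x),
\]
with $F(x,y):=1$ if $P_iy=0$.

If $\langle x,y\rangle\ge\gamma$, then $|P_ix-P_iy|\le\epsilon\le\frac12|P_ix|$. So $P_iy$ is nonzero and makes an angle of at most $\pi/6$ with $P_ix$, and $F(x,y)=1$. If $\langle x,y\rangle\le-\gamma$, the same holds for $-P_iy$, and $F(x,y)=-1$. Thus $F$ is a $\gamma$-completion.

The sets $H_x$ fall into $m$ families, according to $i(x)$, each of VC dimension at most $\VC(F')$. By \eqref{e:union},
\[
\VC(F)\lesssim\frac{n'}{\log n'}+\log m\lesssim\frac{(1-\gamma)n}{\log n},
\]
where we used $(1-\gamma)n\ge\sqrt n$. The proof of Theorem~\ref{t:main} is finished. \qed

\subsection{Remarks}
The two halves of the proof meet the same logarithm. In \S\ref{s:coupling}, polynomially many measurements of a class of dimension $v$ reveal $O(v\log n)$ bits about the signal. In \eqref{e:F}, each of about $\log n$ digits depends on $b$ new bits of the signal. But for a given set of $32b$ directions, all except three of the steps before stopping have only polynomially many choices.

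Our lower bound gives nothing when $1-\gamma\lesssim(\log n)/n$. The \emph{spherical dimension} problem of \cite{CMW} corresponds to letting $\gamma$ tend to one before $n$ tends to infinity, and we do not settle that version. Nor do we claim that the bounds in Corollary~\ref{c:comm} are sharp.

\section{Background on VC Dimension and Entropy}\label{s:background}

\subsection{VC Dimension}
A family of sets \emph{shatters} a finite set $S$ if its traces on $S$ include every subset of $S$. Its VC dimension is the largest size of a shattered set. Sauer's Lemma \cite{Sauer} says that if the dimension is at most $v$, then the number of traces on $N$ points is at most
\begin{equation}\label{e:sauer}
\sum_{i=0}^v\binom Ni\le(N+1)^v .
\end{equation}
For $N\ge v\ge1$, the sum is also at most $(eN/v)^v$. If a union of $m$ such families shatters $N\ge v$ points, then $2^N\le m(eN/v)^v$, and so
\begin{equation}\label{e:union}
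N\lesssim v+\log m .
\end{equation}

The next lemma is the classical perceptron argument \cite{Novikoff}.

\begin{lemma}\label{l:perceptron}
Let $S\subset\Sn$ have $N$ elements, and let $0<\kappa<1$. There is a set of at most $(2N+1)^{1/\kappa^2}$ vectors in $\mathbb R^n$ such that, for each $x\in\Sn$, one of them, $x'$, satisfies $|\langle x-x',y\rangle|\le\kappa$ for all $y\in S$.
\end{lemma}

\begin{proof}
Start with $x'=0$. While some $y\in S\cup(-S)$ has $\langle x-x',y\rangle>\kappa$, replace $x'$ by $x'+\kappa y$. Each replacement lowers $|x-x'|^2$ by more than $\kappa^2$. So the process ends at a sum of at most $\kappa^{-2}$ vectors from $\pm\kappa S$.
\end{proof}

\subsection{Entropy and Monotone Couplings}
We use the following facts about Shannon entropy, measured in bits; see \cite{CT}. It obeys the chain rule, conditioning does not increase it, and a variable with at most $N$ values has entropy at most $\log N$. The binary entropy function satisfies the standard inequalities
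\begin{equation}\label{e:binary}
4f(1-f)\le h(f)\le1-2(f-\tfrac12)^2,\qquad0\le f\le1 .
\end{equation}
Fano's inequality states that, for a probability measure $p$ on $Q$ and any $a\in Q$,
\begin{equation}\label{e:fano}
\Ent(p)\le1+(1-p(a))\log q .
\end{equation}

Talagrand's inequality \cite{Talagrand}, in dimension one, reads as follows. If a probability measure on $\mathbb R$ has relative entropy $\Lambda$, in nats, with respect to the standard gaussian measure, then the two quantile functions are within $\sqrt{2\Lambda}$ in $L^2(0,1)$. The uniform measure on $(-1,1)$ is the image of the gaussian measure under an increasing $1$-Lipschitz bijection. So the same inequality holds with the uniform measure in place of the gaussian.

\begin{lemma}\label{l:scalar}
Let $p$ be a probability measure on $Q$, and let $(\alpha,\beta)$ have law $\pi_p$.
\begin{enumerate}
\item If $q=2$, then $\PP(\alpha\ne\beta)\le\sqrt{\Delta(p)/2}$.
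\item $\E(\alpha-\beta)^2\le4\Delta(p)+8/q^2$.
\item $\E\,\alpha\beta\ge0$. If $q\ge16$ and $\Delta(p)\le\frac14\log q$, then $\E\,\alpha\beta\ge1/(8q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be the uniform point of $(0,1)$ that defines the coupling.

(1) We have $\PP(\alpha\ne\beta)=|p(a)-\frac12|$ for either $a\in Q$. Now use the upper bound in \eqref{e:binary}.

(2) Spread each mass $p(a)$ uniformly over the interval of length $2/q$ centered at $a$. The resulting measure has relative entropy $\Delta(p)\ln2\le\Delta(p)$ with respect to the uniform measure on $(-1,1)$. Its quantile function at $U$ is within $1/q$ of $\alpha$, and $2U-1$ is within $1/q$ of $\beta$. By Talagrand's inequality, $\|\alpha-\beta\|_2\le\sqrt{2\Delta(p)}+2/q$. Squaring gives the claim.

(3) Let $\mu\in Q$ be the value of $\alpha$ at $U=\frac12$, and put $\theta:=\PP(\alpha\ne\mu)$. By monotonicity, $(\alpha-\mu)\beta\ge0$ almost surely. Also $\E\beta=0$, and $|\beta|\ge\frac12|2U-1|$. The variable $|2U-1|$ is uniform on $(0,1)$, so its integral over an event of probability $\theta$ is at least $\theta^2/2$. Hence
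\[
\E\,\alpha\beta=\E\,|\alpha-\mu|\,|\beta|\ge\frac1q\,\E\bigl[|2U-1|\,\mathbf 1_{\alpha\ne\mu}\bigr]\ge\frac{\theta^2}{2q}.
\]
Under the additional hypotheses, \eqref{e:fano} gives $\theta\ge\frac34-\frac1{\log q}\ge\frac12$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHHM} N. Alon, S. Hanneke, R. Holzman and S. Moran, \emph{A theory of PAC learnability of partial concept classes}, FOCS 2021.

\bibitem{BL} D. Bilyk and M. T. Lacey, \emph{Random tessellations, restricted isometric embeddings, and one bit sensing}, arXiv preprint, 2015.

\bibitem{BHHLT} A. Blondal, H. Hatami, P. Hatami, C. Lalov and S. Tretiak, \emph{Borsuk--Ulam and replicable learning of large-margin halfspaces}, arXiv preprint, 2025.

\bibitem{CHHH} T.-M. Cheung, H. Hatami, P. Hatami and K. Hosseini, \emph{Online learning and disambiguations of partial concept classes}, ICALP 2023.

\bibitem{CG} B. Chor and O. Goldreich, \emph{Unbiased bits from sources of weak randomness and probabilistic communication complexity}, SIAM J. Comput. \textbf{17} (1988), 230--261.

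\bibitem{CMW} B. Chornomaz, S. Moran and T. Waknine, \emph{Spherical dimension}, COLT 2025.

\bibitem{CT} T. M. Cover and J. A. Thomas, \emph{Elements of Information Theory}, 2nd ed., Wiley, 2006.

\bibitem{DM} S. Dirksen and S. Mendelson, \emph{Non-Gaussian hyperplane tessellations and robust one-bit compressed sensing}, J. Eur. Math. Soc. \textbf{23} (2021), 2913--2947.

\bibitem{Eldan} R. Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. \textbf{23} (2013), 532--569.

\bibitem{Gavinsky} D. Gavinsky, \emph{Unambiguous parity-query complexity}, Random Structures Algorithms, 2025.

\bibitem{GHRSSY} M. G\"o\"os, N. Harms, A. Riazanov, A. Sofronova, D. Sokolov and W. Yuan, \emph{Pseudodeterministic communication complexity}, preprint, 2025.

\bibitem{HHM} H. Hatami, K. Hosseini and X. Meng, \emph{A Borsuk--Ulam lower bound for sign-rank and its applications}, STOC 2023.

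\bibitem{HKS} D. Haussler, M. Kearns and R. E. Schapire, \emph{Bounds on the sample complexity of Bayesian learning using information theory and the VC dimension}, Machine Learning \textbf{14} (1994), 83--113.

\bibitem{KNR} I. Kremer, N. Nisan and D. Ron, \emph{On randomized one-round communication complexity}, Comput. Complexity \textbf{8} (1999), 21--49.

\bibitem{Marton} K. Marton, \emph{A simple proof of the blowing-up lemma}, IEEE Trans. Inform. Theory \textbf{32} (1986), 445--446.

\bibitem{Novikoff} A. B. J. Novikoff, \emph{On convergence proofs for perceptrons}, Proc. Sympos. Math. Theory of Automata, 1962, 615--622.

\bibitem{Sauer} N. Sauer, \emph{On the density of families of sets}, J. Combin. Theory Ser. A \textbf{13} (1972), 145--147.

\bibitem{Talagrand} M. Talagrand, \emph{Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal. \textbf{6} (1996), 587--600.

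\end{thebibliography}

\end{document}
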